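\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\f}{\frac}
\newcommand{\al}{\alpha}
\newcommand{\ta}{\tilde\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\sA}{\mathsf A}
\newcommand{\w}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
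\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-uniqueness for 2-D Prandtl system]{On the non-uniqueness of smooth solutions of 2-D Prandtl system beyond the Gevrey class 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the 2-D Prandtl system are not determined by their data. For every smooth shear initial datum whose derivatives have Gaussian decay, and in particular for the fluid at rest, we construct a smooth outer flow, depending on time only, for which the system has a second solution besides the shear flow. This solution depends on the tangential variable $x$. It is $C^\infty$ in all variables, approaches the outer flow at a Gaussian rate, and is of Gevrey class $s$ in $x$ for every $s>2$. Since uniqueness holds in the Gevrey class 2 by the theorem of Dietert and G\'erard-Varet, the index 2 is the exact threshold for uniqueness.
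\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the question whether a smooth solution of the 2-D Prandtl system
\begin{equation}\label{P}
\left\{\begin{aligned}
&\p_tu+u\p_xu+v\p_yu-\p_y^2u+\p_xP^{\rm E}=0,\qquad (x,y)\in\T\times\R_+,\\
&\p_xu+\p_yv=0,\\
&(u,v)|_{y=0}=0,\qquad \lim_{y\to+\infty}u=U^{\rm E}(t,x),\qquad u|_{t=0}=u_0,
\end{aligned}\right.
\end{equation}
is determined by the data $(u_0,U^{\rm E})$. Here $(u,v)$ is the velocity in the boundary layer of a slightly viscous fluid, and the outer flow $U^{\rm E}$ fixes the pressure gradient through Bernoulli's law $\p_xP^{\rm E}=-\p_tU^{\rm E}-U^{\rm E}\p_xU^{\rm E}$.

The term $v\p_yu$ loses one tangential derivative, both in the estimate of a solution and in the estimate of the difference of two solutions. The known uniqueness theorems compensate for this loss by monotonicity or by strong regularity. When $\p_yu>0$, local well-posedness is due to Oleinik \cite{OS}, and energy proofs were given in \cite{AWXY,MW}. We refer to \cite{XZZ} for the global theory under a favorable pressure, and to \cite{ZW} for monotone data with degenerate critical points. Without monotonicity, the system was solved for analytic data by Sammartino and Caflisch \cite{SC}, and for Gevrey data with non-degenerate critical points in \cite{GM,LY}. Dietert and G\'erard-Varet \cite{DG} then proved existence and uniqueness in the Gevrey class 2 in $x$, with no structural assumption (see also \cite{LMY}). The long time behavior of small solutions is the subject of \cite{IV,PZ} in the analytic class, and of the work of Wang, Wang and Zhang \cite{WWZ} in the Gevrey class 2.

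The index 2 is called optimal in \cite{DG,WWZ} on the basis of a linear result. G\'erard-Varet and Dormy \cite{GD} showed that, near a non-monotone shear flow, perturbations of frequency $k$ can grow at a rate of order $\sqrt k$. It follows that the nonlinear flow is not Lipschitz continuous in Sobolev spaces \cite{GN,GuN}. Recently De Anna and Kortum \cite{DK} found Gevrey 4 data for which the linearized system has no solution. These results do not exclude that a smooth solution is unique whenever it exists. Many ill-posed problems behave in this way, for instance the backward heat equation, and also the sideways heat equation, whose growth rate is precisely $\sqrt k$. To our knowledge, the uniqueness of $C^\infty$ solutions of \eqref{P} has remained open.

We shall answer this question in the negative, for data which do not depend on $x$. As in \cite{PZ}, we take $U^{\rm E}=f(t)$, so that \eqref{P} reads
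\begin{equation}\label{Pf}
\left\{\begin{aligned}
&\p_tu+u\p_xu+v\p_yu-\p_y^2u=f'(t),\qquad \p_xu+\p_yv=0,\\
&(u,v)|_{y=0}=0,\qquad \lim_{y\to+\infty}u=f(t),\qquad u|_{t=0}=u_0(y).
\end{aligned}\right.
\end{equation}
In a moving frame, this is the flow over a flat plate which slides in its own plane. One solution is the shear flow $(U(t,y),0)$, obtained from the heat equation $\p_tU-\p_y^2U=f'$. Our result is that there can be others.

\begin{thm}\label{main}
Let $u_0\in C^\infty([0,\infty))$ satisfy $u_0(0)=0$ and $|\p_y^mu_0|\le C_me^{-c_0y^2}$ for some $c_0>0$ and all $m\ge1$. Then there exist $T>0$ and $f\in C^\infty([0,1+T])$ such that \eqref{Pf} has, besides the smooth shear flow $(U,0)$, a solution $(u,v)\in C^\infty([0,1+T]\times\T\times[0,\infty))$ with the following properties.
\begin{itemize}
\item[(1)] One has $u=U$ for $t\le1$, while the wall shear $\p_yu(t,x,0)$ is a non-constant function of $x$ along a sequence of times decreasing to $1$.
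\item[(2)] There is $c>0$ such that for every $s>2$ and $i,m\ge0$ one has, with $C=C(s,i,m)$,
\begin{equation}\label{gev}
|\p_t^i\p_y^m\p_x^p(u-U)(t,x,y)|\le C^{p+1}(p!)^se^{-cy^2}\qquad\text{for all }p\ge0.
\end{equation}
\end{itemize}
\end{thm}

\begin{rmk}
\begin{itemize}
\item[(1)] The condition $s>2$ is sharp. Theorem 1 of \cite{DG} gives local uniqueness among the solutions for which $u-U^{\rm E}$, $\p_yu$ and $\p_y^2u$ are Gevrey 2 in $x$, with values in polynomially weighted $L^2$ spaces in $y$. Hence \eqref{gev} with $s=2$ would force $u=U$ near $t=1$.

\item[(2)] The translates of $u$ in $x$ form a continuum of solutions with the same data. One may take $u_0=0$. In that case our construction gives $\p_yU>0$ for $0<t<1$, so that the flow branches at the very moment when the wall shear returns to zero. The symmetry $(u,f)\mapsto(m^{-1}u(t,mx,y),m^{-1}f)$, with $m$ a large integer, then makes $f$ as small as one wishes.

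\item[(3)] The function $f$ is smooth but not analytic, and its time dependence is essential to the proof. We do not know whether uniqueness can fail for a constant outer flow.

\item[(4)] The second solution is an inverse cascade. Waves are amplified while the wall shear is negative, their beats start waves of lower frequency, and they are then destroyed while the wall shear is positive. Passing a solution from higher to lower frequencies along a sequence of time intervals is the scheme of the classical counterexamples to uniqueness \cite{Pl}. M\'etivier \cite{Me} showed that smooth solutions of analytic nonlinear systems can be non-unique, and nonlinear inverse cascades were used in \cite{Ch,CP,CDP} to build solutions which are not smooth at the branching time. The waves we use are known formally from the theory of marginal separation \cite{Sm,RS}. We also use complex scaling \cite{AC}, the bootstrap from linear to nonlinear instability \cite{GS}, and a nonlinear form of the change of unknown of \cite{DG,LMY}.
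\end{itemize}
\end{rmk}

We close the introduction with some notation. We write $Z=\sum_{k\in\Z}Z_ke^{ikx}$ and $\w k=1+|k|$. A dot denotes a time derivative. The letters $C$ and $c$ denote positive constants which may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. The proof proceeds by stages indexed by an integer $n$. Constants never depend on $n$ or on the frequency, and $o(1)$ is a quantity which tends to zero as $n\to\infty$, uniformly in everything else.

\section{Preliminary}

\subsection{Parabolic estimates}
Our unknowns will be pairs $Z=(w,j)$ of functions of a normal variable $Y\ge0$, subject to
\begin{equation}\label{bc}
w|_{Y=0}=0,\qquad \p_Yj|_{Y=0}=0 .
\end{equation}
For a time interval $I$, let $\cC^0(I)$ and $\cC^2(I)$ be the parabolic H\"older spaces $C^{\f14,\f12}_{t,Y}$ and $C^{1+\f14,2+\f12}_{t,Y}$ on $I\times\R_+$. Let $Z$ satisfy \eqref{bc} and $\p_tZ-b_2\p_Y^2Z+b_1\p_YZ+b_0Z=F$. Assume that $b_2$ is a complex scalar function with $|b_2-1|\le\f12$, and that the $\cC^0$ norms of the $b_i$ are at most $\delta^{-1}$, with $\delta\le1$. The Schauder estimate \cite[Chapters IV and VII]{LSU} gives, after rescaling,
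\begin{equation}\label{sch}
\|Z\|_{\cC^2([t-\delta,t])}\le C\delta^{-C}\bigl(\|F\|_{\cC^0([t-2\delta,t])}+\|Z\|_{L^\infty([t-2\delta,t];L^2)}\bigr).
\end{equation}
If $Z$ starts from compatible data at a time $s>t-2\delta$, one truncates the intervals and adds $\|Z(s)\|_{C^{5/2}}$ inside the parentheses. The estimate can be localized in $Y$.

\subsection{The wall mode}
For $k>0$ and $\ka>0$, we set
\[
\cH_kZ=\Bigl(-\p_Y^2+\f{ik\ka}2Y^2\Bigr)Z-(2\ka j,\ ikw),\qquad
\w{Z,\tilde Z}_k=\int_0^\infty\Bigl(\f{ik}{2\ka}w\tilde w+j\tilde j\Bigr)dY .
\]
The operator $\cH_k$ will arise by linearization around the profile $\ka Y^2/2$. Under \eqref{bc} it is symmetric for the bilinear form $\w{\cdot,\cdot}_k$. Let $\mathfrak h$ be the solution of $\mathfrak h''=z^2\mathfrak h$ with $\mathfrak h(0)=1$ and $\mathfrak h(+\infty)=0$. It is entire, it has Gaussian decay in the closed subsectors of $|\arg z|<\f\pi4$, and $\mathfrak h>0>\mathfrak h'$ on $[0,\infty)$. We define
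\[
h_k(Y)=\mathfrak h\bigl((ik\ka/2)^{\f14}Y\bigr),\qquad e_k=(\ka Yh_k,-h_k'),\qquad
\nu_k=-\f{ik}{2h_k'(0)}=c_1\ka^{-\f14}e^{\f{3\pi i}8}k^{\f34},
\]
where $c_1>0$ is an absolute constant.

\begin{lem}\label{mode}
The pair $e_k$ satisfies \eqref{bc} and $\cH_ke_k=0$. For every smooth rapidly decaying function $g$,
\begin{equation}\label{pair}
\w{(\ka Yg,-g'),e_k}_k=-g(0)h_k'(0),\qquad\text{and}\qquad ik\w{Ye_k,e_k}_k=\nu_k\w{e_k,e_k}_k .
\end{equation}
\end{lem}

\begin{proof}
The first assertion follows from $h_k''=\f{ik\ka}2Y^2h_k$. By the same equation, the first pairing equals $\int(gh_k')'\,dY$. In particular $\w{e_k,e_k}_k=-h_k'(0)$. Finally $\w{Ye_k,e_k}_k=\int Y(h_kh_k')'\,dY=\f12$.
\end{proof}

Fix $0<\theta_0\le\f1{10}$. We consider $\cH=\cH_1-i\al Y$, with the conditions \eqref{bc}, in the space $L^2$ of the ray $Y=(1-i\theta_0)r$, $r>0$. Let $\Pi Z=Z-\w{Z,e_1}_1\w{e_1,e_1}_1^{-1}e_1$ if $\al=0$, and $\Pi Z=Z$ if $\al<0$.

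\begin{lem}\label{spec}
Let $(\ka,\al)$ range over a compact subset of $(0,\infty)\times\{0\}$, or of $(0,\infty)\times(-\infty,0)$. For some $c>0$, the seminorm
\[
\mathsf B(Z)=\sup_{s\ge0}e^{cs}\|e^{-s\cH}\Pi Z\|_{L^2}
\]
is equivalent to $\|\Pi Z\|_{L^2}$ and satisfies $\mathsf B(e^{-s\cH}Z)\le e^{-cs}\mathsf B(Z)$. It is a Lipschitz function of $(\ka,\al)$, with constant $C\|Z\|_{L^2}$.
\end{lem}

\begin{proof}
The coefficients of $-\p_r^2$ and of $r^2$ in $\cH$ have positive real parts. Hence $\cH$ is defined by a sectorial form, has compact resolvent, and depends holomorphically on $(\ka,\al)$.

After diagonalizing the constant coupling matrix, the eigenvalue equation splits into two Weber equations. A solution is therefore square integrable on our ray if and only if it is so on the ray $\arg Y=-\f\pi8$. On the latter, $z=(i\ka/2)^{\f14}Y$ is real. After multiplying $w$ by a constant, $\cH$ becomes
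\[
(\ka/2)^{\f12}e^{\f{i\pi}4}\mathsf H+(\ka/2)^{-\f14}|\al|e^{\f{3\pi i}8}z,\qquad
\mathsf H(\zeta_1,\zeta_2)=(-\p_z^2+z^2)(\zeta_1,\zeta_2)-2(\zeta_2,\zeta_1).
\]
The operator $\mathsf H$ is self-adjoint and has the positive null vector $(p_1,p_2)=(z\mathfrak h,-\mathfrak h')$. Its quadratic form can thus be written
\[
\int_0^\infty\Bigl(p_1^2|(\zeta_1/p_1)'|^2+p_2^2|(\zeta_2/p_2)'|^2+2p_1p_2|\zeta_1/p_1-\zeta_2/p_2|^2\Bigr)dz .
\]
It follows that all eigenvalues of $\cH$ have positive real part, except for the eigenvalue $0$ when $\al=0$, whose eigenspace is spanned by $e_1$. This eigenvalue is algebraically simple, because $\cH_1$ is symmetric and $\w{e_1,e_1}_1\ne0$.

The Dunford integral now gives $\|e^{-s\cH}\Pi\|\le Ce^{-cs}$. This bound is uniform for $\ka$ (when $\al=0$), or for $(\ka,\al)$ (when $\al<0$), in a complex neighborhood of the given compact set. Cauchy's inequality gives the same bound for the derivatives in these parameters, and the lemma follows.
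\end{proof}

\section{Sketch of the proof of Theorem \ref{main}}

From now on we shift time by one unit. The initial datum is given at $t=-1$, and the branching takes place at $t=0$.

\subsection{A local formulation of the problem}
We replace $y$ by a coordinate $Y$ which vanishes at the wall and solves $(\p_t+u\p_x+v\p_y-\p_y^2)Y=0$. It is a diffusive particle label in the sense of \cite{Co}, and its linearization is essentially the auxiliary function of \cite{DG}. In the variables $(t,x,Y)$, the velocity $u$ and the Jacobian $J=\p_yY$ satisfy
\begin{equation}\label{uJ}
\left\{\begin{aligned}
&\p_tu+u\p_xu-J^2\p_Y^2u=f',\\
&\p_tJ+u\p_xJ-J\p_xu-J^2\p_Y^2J=0,\qquad u|_{Y=0}=\p_YJ|_{Y=0}=0 .
\end{aligned}\right.
\end{equation}
This system has no nonlocal term. We only need the converse implication.

\begin{lem}\label{back}
Let $(u,J)$ be a smooth solution of \eqref{uJ} with $|J-1|\le\f12$, and put
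\[
y=\int_0^YJ^{-1}dY',\qquad v=\p_ty+u\p_xy+\p_YJ .
\]
As functions of $(t,x,y)$, $u$ and $v$ satisfy the equations and the wall conditions of \eqref{Pf}.
\end{lem}

\begin{proof}
The Eulerian derivatives in $t$, $x$ and $y$ are $\p_t-J\p_ty\,\p_Y$, $\p_x-J\p_xy\,\p_Y$ and $J\p_Y$. By the choice of $v$, the Eulerian transport-diffusion operator equals $\p_t+u\p_x-J^2\p_Y^2$. The Eulerian divergence equals $\p_xu+J(\p_tJ^{-1}+u\p_xJ^{-1}+\p_Y^2J)$, which vanishes by the second equation of \eqref{uJ}. At the wall, $v=\p_YJ=0$.
\end{proof}

We write $u=U(t,Y)+w$ and $J=1+j$. For $Z=(w,j)$, the system \eqref{uJ} becomes
\begin{equation}\label{Z}
\cL Z=Q(Z),
\end{equation}
with the boundary conditions \eqref{bc}, where
\begin{align*}
\cL Z&=\p_tZ+U\p_xZ-\p_Y^2Z-\bigl(2j\p_Y^2U,\ \p_xw\bigr),\\
Q(Z)&=-w\p_xZ+(2j+j^2)\p_Y^2Z+\bigl(j^2\p_Y^2U,\ j\p_xw\bigr).
\end{align*}
We denote by $Q_2$ the quadratic part of $Q$, and by $\cL_k$ the operator $\cL$ with $\p_x$ replaced by $ik$.

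\subsection{Ansatz}
Let
\[
\tau_n=2^{-n},\quad k_n=2^{n^3},\quad K_n=k_n^{\f32},\quad s_n=4\tau_n,\quad t_n=5\tau_n,\quad I_n=[s_n,s_{n-1}].
\]
The ratio $k_n/k_{n-1}$ is $k_n^{o(1)}$, but for large $n$ it exceeds any fixed power of $\tau_n^{-1}$. Fix $\mathfrak b\in C_c^\infty((0,1))$, equal to $1$ on $[\f13,\f23]$ and monotone on each side of this interval, and set
\[
a(t)=\sum_{n\ge1}\Bigl(\tau_nk_n^{-\f14}\,\mathfrak b(t/\tau_n-4)-\tau_n^2k_{n-1}^{-\f14}\,\mathfrak b(t/\tau_n-6)\Bigr).
\]
This function is smooth on $\R$ and vanishes for $t\le0$. We now choose $f$ in such a way that the wall shear of $U$ is $-a(t)$ for $t\ge0$.

Extend $u_0'$ to a smooth function on $\R$ vanishing for $y\le-1$. Let $\omega^0$ be the solution of the heat equation on $\R$ with this datum at $t=-1$. For a smooth function $g(t)$ vanishing for $t\le-1$, the potential
\[
\mathcal P[g](t,y)=\int_0^\infty g(t-s)\f y{\sqrt{4\pi s^3}}e^{-\f{y^2}{4s}}ds
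\]
solves the heat equation on $\R_+$ with boundary value $g$. Choose $g$ with $g(t)=-\omega^0(t,0)$ for $t\ge0$, and define
\[
U(t,Y)=\int_0^Y\bigl(\omega^0+\mathcal P[g-a]\bigr)dy,\qquad f(t)=U(t,+\infty),\qquad \ka(t)=\p_Y^2U(t,0).
\]
Then $U$ is smooth, $U(-1)=u_0$ and $\p_tU-\p_Y^2U=-\ka=f'$. By adding to $g$ a large nonnegative function supported in $[-1,0]$, we arrange that $\ka(0)>0$. If $u_0=0$, we simply take $g>0$ on $(-1,0)$.

The explicit formulas show that, for $|t|\le\f12$, the function $U$ is holomorphic in a fixed sector around $\R_+$. In this sector $U-f$ and all its derivatives are $O(e^{-c|Y|^2})$. For small $t\ge0$ we have $\ka\asymp1$ and
\begin{equation}\label{tay}
U=-aY+\tfrac\ka2Y^2-\tfrac{\dot a}6Y^3+O(|Y|^4),\qquad \p_Y^2U=\ka-\dot aY+O(|Y|^2).
\end{equation}

The objects of Section 2 are henceforth taken with $\ka=\ka(t)$. We set
\begin{gather*}
\al_k=a|k|^{\f14},\qquad \mu_k=a\nu_k,\\
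D_n(t)=\int_{[t,\infty)\cap[s_n,t_n]}\Re\mu_{k_n}\,dt',\qquad \La_n=D_n(s_n),\qquad \Ga_n=\tfrac12\La_{n-1}.
\end{gather*}
Thus $\La_n\asymp\tau_n^2k_n^{1/2}$ and $\Ga_n=k_n^{1/2-o(1)}$, and $\La_n/\Ga_n$ exceeds any fixed power of $\tau_n^{-1}$ for large $n$. We work on $[0,T]$ with $T=s_{n_0-1}$, where $n_0$ is a large integer which is chosen last. Finally we put
\[
S_n=\{k_n+k_{n-1}+\dots+k_m:\ n_0\le m\le n\},\qquad\text{so that}\qquad S_n=\{k_n\}\cup(k_n+S_{n-1}).
\]

Let us explain these choices. Formally, if $Z_k\approx A_ke_k$ and $|\al_k|\ll1$, then
\[
\dot A_k\approx\mu_kA_k-\tfrac\ka2\nu_k\sum_lA_lA_{k-l}.
\]
The waves with frequencies in $S_n$ gain a factor of about $e^{\La_n}$ on $[4\tau_n,5\tau_n]$, and will reach the size $e^{-\Ga_n}$. On $[5\tau_n,6\tau_n]$ their beats create waves with frequencies in $S_{n-1}$ and size $e^{-2\Ga_n}=e^{-\La_{n-1}}$, which is what the next stage needs. On $[6\tau_n,7\tau_n]$ the positive wall shear hardly affects the new waves. It reduces the old ones to the size $e^{-c\sqrt k}$, with $c$ independent of $n$, so that later stages cannot revive them. This damping acts only near the wall. We must therefore also show that no more than $e^{-c\sqrt k}$ ever escapes from the wall, and for this we shall use complex values of $Y$.

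\subsection{The key estimates}
Sections \ref{lin} and \ref{app} are devoted to the construction of an approximate solution, in which the cascade starts at a finite stage $\bar n$.

\begin{prop}\label{P1}
There is $\theta_0>0$ such that the following holds for all large $n_0$ and all $\bar n>n_0$. There is a real pair $W=(w,j)$, of class $\cC^2$ on $[s_{\bar n},T]$ and satisfying \eqref{bc}, whose initial value is smooth and vanishes to fourth order at $Y=0$. For $n_0\le n\le\bar n$, it has the following properties on $I_n$.
\begin{itemize}
\item[(1)] One has $W_k=0$ for $|k|>K_n$, and
\[
\|W_k\|_{\cC^2(I_n)\cap L^\infty(I_n;L^2)}\le\exp\Bigl(-\tfrac15\Ga_n-\min\bigl\{\tau_n\Ga_n|k|/k_n,\ \tfrac12\theta_0|k|^{\f12}\bigr\}\Bigr).
\]
\item[(2)] The error $E=\cL W-Q(W)$ satisfies $\|E_k\|_{\cC^0(I_n)\cap L^\infty(I_n;L^2)}\le e^{-\f12\theta_0|k|^{1/2}}$. Moreover $E_k=0$ if $|k|\le K_{n-1}$, and also if $|k|\le K_n$ and $t\le7\tau_n$.
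\item[(3)] At $t=t_n$ and $Y=0$, the Fourier coefficient of index $k_n$ of $(1+j)\p_Yw$ has modulus at least $ce^{-\Ga_n}$.
\end{itemize}
\end{prop}

The error is removed in Section \ref{cor} by a Gevrey 2 energy estimate. Let $\mathbb P$ be the projection on the frequencies $|k|\le K_{\bar n}$.

\begin{prop}\label{P2}
The problem $\cL Z=\mathbb PQ(Z)$, $Z(s_{\bar n})=W(s_{\bar n})$, with the conditions \eqref{bc}, has a solution on $[s_{\bar n},T]$, and
\[
\|Z_k-W_k\|_{\cC^2(I_n)}\le\exp\bigl(-c(k_n^{\f58}+|k|^{\f12})\bigr)\qquad\text{for }n_0\le n\le\bar n .
\]
\end{prop}

The return to the Eulerian variables is carried out in Appendix \ref{eul}.

\begin{prop}\label{P3}
Let $Z$ be a real solution of \eqref{Z}, \eqref{bc} for $t\le T$, which vanishes for $t\le0$. Assume that $|j|\le\f12$ and that $\|Z_k\|_{\cC^2}\le C_se^{-|k|^{1/s}}$ for every $s>2$. Then $Z$ is smooth, and the function $u(t,x,y)$ of Lemma \ref{back} satisfies \eqref{gev}.
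\end{prop}

\subsection{Proof of Theorem \ref{main}}
Let $Z^{\bar n}$ be the solution given by Proposition \ref{P2}. Since $\Ga_n$ and $\tau_n\Ga_n$ are both $k_n^{1/2-o(1)}$, Propositions \ref{P1} and \ref{P2} give, for every $s>2$,
\[
\|Z^{\bar n}_k\|_{\cC^2(I_n)}\le C_s\exp\bigl(-\tfrac1{10}\Ga_n-|k|^{\f1s}\bigr)\qquad\text{for }n_0\le n\le\bar n .
\]
By the Arzel\`a--Ascoli theorem, a subsequence converges as $\bar n\to\infty$ to a solution $Z$ of \eqref{Z}, \eqref{bc} on $(0,T]$ with the same bounds. Because of the factor $e^{-\Ga_n/10}$, the extension of $Z$ by zero to $t\le0$ satisfies the hypotheses of Proposition \ref{P3}. We obtain a smooth solution of \eqref{Pf} which satisfies \eqref{gev} and equals $U$ for $t\le0$.

Since $a(t_n)=0$, its wall shear at the time $t_n$ is $(1+j)\p_Yw|_{Y=0}$. The Fourier coefficient of index $k_n$ of this function has modulus at least $ce^{-\Ga_n}-C\exp(-ck_n^{5/8})$, which is positive for all $n\ge n_0$. This proves the theorem. \qed

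\section{The estimates of the linearized system}\label{lin}

In this section $t\in I_n$ with $n\ge n_0$, and $|k|\le K_n$. We write $X\preceq X'$ if $X\le\exp(Ck_n^{1/3})X'$. Such a factor is $e^{o(\Ga_n)}$ and will be harmless. Note that
\begin{equation}\label{alpha}
|\al_k|+|\dot\al_k|\le k_n^{\f18+o(1)} .
\end{equation}
The constants introduced below are chosen in the order $d,\theta_0,\al_1,\al_0,k_*,L,n_0$. Here $d$, $\theta_0$ and $\al_0$ are small and the others are large.

\subsection{Contours and weights}
Let $\chi$ be smooth, with $0\le\chi(r)\le r$, $\chi=r$ on $[0,3d]$ and $\chi=0$ on $[4d,\infty)$. The function $\psi=r\chi$ is smooth and nonnegative, and equals $r^2$ near $0$, so that $|\psi'|^2\le C\psi$. Let $\varrho$ and $\varrho_0$ be smooth cutoffs, equal to $1$ on $[0,2d]$ and $[0,d]$, and supported in $[0,3d]$ and $[0,2d]$ respectively. We consider functions on
\[
\mathcal O=\{r-i\theta\chi(r):\ r\ge0,\ |\theta|\le\theta_0\}
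\]
which are holomorphic in its interior, and we write $Z^\theta(r)=Z(r-i\theta\chi(r))$. Reality means $Z_{-k}(Y)=\overline{Z_k(\bar Y)}$, so it is enough to prove linear estimates for $k\ge0$.

The parabolic problems of Sections \ref{lin} and \ref{app} preserve this class. Indeed they involve finitely many Fourier modes, and can be solved on each contour separately, with $\p_Y=(1-i\theta\chi')^{-1}\p_r$. By the implicit function theorem the solution is holomorphic in $\theta$ near $[-\theta_0,\theta_0]$. For small imaginary $\theta$ the contour is a reparametrization of $\R_+$, so uniqueness gives $\p_\theta Z^\theta=-i\chi\p_YZ^\theta$. This identity extends to real $\theta$, where it is the Cauchy--Riemann equation.

On $I_n$ we use the weights
\begin{equation}\label{phi}
\phi_k^\theta(t,r)=|k|^{\f12}\Bigl((\theta_0+\theta\operatorname{sgn}k)\psi(r)+\rho_n(t)(1-\varrho(r))\Bigr)+\varrho(r)\Phi(t,k),
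\end{equation}
where $\rho_n(t)=\theta_0-Lt-s_n\in[\f12\theta_0,\theta_0]$. Far from the wall this is a Gevrey 2 weight. To define its value $\Phi$ at the wall, we set
\begin{gather*}
\Psi_m(t,\xi)=\min\Bigl\{\bigl(\tfrac34D_m(t)+\tau_m\Ga_m\bigr)\f\xi{k_m},\ \rho_n(t)\xi^{\f12}\Bigr\}\qquad\text{for }m=n-1,\,n,\\
|k|_n=\min\Bigl\{\tau_n^{-15}k_{n-1},\ \ \tfrac12\min_{m\in\Z}\bigl(|k-mk_n|+|k-m(k_n+k_{n-1})|\bigr)\Bigr\}.
\end{gather*}
Up to the truncation, $2|k|_n/k_{n-1}$ measures how many waves of $\pm S_n$ are needed to produce the frequency $k$. Let $\sigma_n(t)$ increase linearly from $0$ to $1$ on the middle third of $[6\tau_n,7\tau_n]$, and be constant before and after. We take
\begin{equation}\label{Phi}
\Phi^0(t,k)=\Psi_n(t,|k|)+\Psi_{n-1}(t,|k|_n),\qquad \Phi=(1-\sigma_n)\Phi^0+\sigma_n\Psi_{n-1}(t,|k|).
\end{equation}

\begin{lem}\label{wt}
\begin{itemize}
\item[(1)] The function $k\mapsto\phi^\theta_k(t,r)$ is nonnegative and subadditive on $\Z$. Moreover
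\[
\min\{\tau_n\Ga_n|k|/k_n,\ \rho_n|k|^{\f12}\}\le\Phi\le2\theta_0|k|^{\f12},\qquad |\p_r\phi^\theta_k|^2\le C\theta_0^2|k|\psi .
\]
\item[(2)] For $k\in S_n$, $\Phi^0=(\f34+o(1))(D_n+\Ga_n)$ and $\Phi\ge\f34\Ga_n$. For $k\in S_{n-1}$, $\Phi=(\f32+o(1))\Ga_n$. For $|k|\le2k_{n-2}$, $\Phi=o(\Ga_n)$.
\item[(3)] One has $\p_t\Phi\le0$, except possibly at points $(t,k)$ where $\al_k\le-\tau_n^{-7/4}$. There $\p_t\Phi\le o(1)|\al_k|^{\f23}|k|^{\f12}$.
\item[(4)] At $t=s_{n-1}$, the weight of $I_{n-1}$ exceeds that of $I_n$ by at most $o(\Ga_n)$. For $|k|\ge k_n$ it is smaller by at least $\Ga_n$.
\end{itemize}
\end{lem}

\begin{proof}
The function $|k|_n$ is subadditive and bounded by $|k|$, and $\Psi_m$ is concave and increasing in $\xi$. This gives (1), since $\psi\ge c$ on the support of $\varrho'$.

One has $|k|_n=|k|$ for $|k|\le\tau_n^{-15}k_{n-1}$, and $\f12k_{n-1}\le|k|_n\le\f12k_{n-1}+2k_{n-2}$ for $k\in S_n$. As $D_{n-1}=2\Ga_n$ on $I_n$, we get (2).

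The $\Psi_m$ do not increase in time. Hence $\Phi$ can increase only if $\dot\sigma_n>0$ and $|k|>\tau_n^{-15}k_{n-1}$. In that case $\al_k\le-\tau_n^{2-15/4}$ and $\p_t\Phi\le3\tau_n^{-1}|k|^{1/2}$, which proves (3).

For (4), the new term $\Psi_{n-2}(t,|k|_{n-1})$ is at most $\tau_n^{-15}\La_{n-2}=o(\Ga_n)$. For $|k|\ge k_n$ the minimum in $\Psi_{n-1}(t,|k|)$ is attained by the second entry. Finally $\rho_{n-1}=\rho_n-4\tau_n$ and $\Ga_n=o(\tau_nk_n^{1/2})$.
\end{proof}

For a pair $Z=(w,j)$ at frequency $k$, and for $i=0,2$, we define
\begin{gather*}
\|Z\|^2=\w k^{-\f14}\int_0^\infty\bigl(\w k|w|^2+|j|^2\bigr)dr,\\
[Z]_i(t)=\sup_{|\theta|\le\theta_0}\Bigl(\sup_{t'\in I}\|e^{\phi^\theta_k(t)}Z^\theta(t')\|+\|e^{\phi^\theta_k(t)}Z^\theta\|_{\cC^i(I)}\Bigr),\qquad I=[t-K_n^{-1},t]\cap I_n .
\end{gather*}
The normalization is such that $\|e_k\|\asymp1$. The weight varies by $O(1)$ on $I$. For a function of $x$, $[Z]_i$ denotes the maximum over its Fourier modes. By Lemma \ref{wt}(1), each bilinear or trilinear term $q$ of $Q$ satisfies
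\begin{equation}\label{prod}
[q(Z,Z',\dots)]_0\le K_n^C\,[Z]_2[Z']_2\cdots
\end{equation}
when its arguments have frequencies $|k|\le K_n$. If the weights of the interacting modes add up to at least the weight of the resulting mode plus a constant $g$, this estimate improves by the factor $e^{-g}$.

In the rest of this section, $\cL_kZ=F$ and \eqref{bc} holds. All the estimates remain true if $\Phi$ is replaced by $\Phi^0$.

\subsection{The energy inequality}
Consider a moving contour $Y=r-i\vartheta(t,r)\chi(r)$ with $|\vartheta|\le\theta_0$ and $|\p_rY-1|\le C\theta_0$. Let $\phi$ be a real weight with $\p_r\phi|_{r=0}=0$. Put $\tilde Z=e^\phi Z(t,Y)$ and $\tilde F=e^\phi F(t,Y)$. If $d$ is small, then $\Im U=-\vartheta\chi(\mathfrak p-a)$ for some function $\mathfrak p\asymp r$, because $\p_YU=-a+\ka Y+O(|Y|^2)$. The coupling term of $\cL_k$ has norm at most $C\w k^{1/2}$, and the motion of the contour adds the drift $\p_tY\,\p_Y$. One integration by parts and Young's inequality give
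\begin{equation}\label{en}
\begin{gathered}
\f12\f d{dt}\|\tilde Z\|^2+\f12\|\p_r\tilde Z\|^2\le(\cV\tilde Z\,|\,\tilde Z)+\|\tilde F\|\|\tilde Z\|,\\
\cV=\p_t\phi-k\vartheta\chi(\mathfrak p-a)+C\bigl(|\p_r\phi|^2+|\p_tY|^2+|\p_r^2Y|^2+\w k^{\f12}\bigr).
\end{gathered}
\end{equation}
Here $(\cdot|\cdot)$ is the inner product of $\|\cdot\|$, and $C$ does not depend on $\theta_0$.

Unless stated otherwise, we take $\vartheta=\theta_0$ and $\phi=\phi_k^{\theta_0}$, and we set
\[
N=\|\tilde Z\|,\qquad N^+=N+\w k^{-\f14}\|\p_r\tilde Z\| .
\]
For small $\theta_0$ the term $|\p_r\phi|^2$ is absorbed by $k\theta_0\chi\mathfrak p$, and we obtain
\begin{equation}\label{V}
\cV\le\varrho\,\p_t\Phi-(1-\varrho)Lk^{\f12}-ck\psi+\theta_0ka\chi+C\w k^{\f12}.
\end{equation}
The next lemma shows that this one contour controls all the others.

\begin{lem}\label{rot}
Let $I=[t-3\w k^{-1/2},t]\cap I_n$ and $\bar\al=\sup_I|\al_k|$. Then
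\begin{equation}\label{reg}
[Z]_2(t)\le K_n^Ce^{C\bar\al^2}\sup_I\bigl(N+[F]_0\bigr),
\end{equation}
where $[Z]_2(s_n)$ has to be added to the supremum if $s_n\in I$. If $F=0$, $\bar\al\le1$ and $s_n\notin I$, then $\|e^{\phi^\theta_k}Z^\theta(t)\|\le C\sup_IN$ for all $|\theta|\le\theta_0$.
\end{lem}

\begin{proof}
For $k=0$, apply \eqref{en} on each fixed contour. For $k>0$ and given $(t,\theta)$, take $\vartheta(t')=\theta+(\theta_0k)^{1/2}(t-t')$ and $\phi=\phi_k^{\vartheta}$. Going backward from $t$, we reach either the contour $\theta_0$ or the time $s_n$ within a time $k^{-1/2}$. On this interval, Lemma \ref{wt} and $\chi^2\le\psi$ give
\[
\cV\le-\theta_0^{\f12}k\psi+C\theta_0k\psi+C(1+\bar\al^2)k^{\f12}\le C(1+\bar\al^2)k^{\f12}.
\]
So \eqref{en} bounds the weighted $L^2$ norm on the contour $\theta$, with the loss $Ce^{C\bar\al^2}$. The H\"older norm is then estimated by \eqref{sch}.
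\end{proof}

\subsection{The estimate of the wall mode}
Let $k\ge k_*$, and let $M$ be a constant with $1+|\dot\al_k|\le M\le Ck^{1/4}$ on the time interval under consideration. Integrating along the ray $Y=(1-i\theta_0)r$, we define the amplitude
\[
A=A[Z]=\w{\varrho_0Z,e_k}_k\big/\w{e_k,e_k}_k,\qquad \sA=e^\Phi A .
\]
Let $\zeta=e^\Phi\varrho_0(k^{\f14}w,k^{-\f14}j)$, regarded as a function of $z=k^{\f14}r$. This rescaling turns $\cH_k$ into $k^{1/2}\cH_1$. Let $B=\mathsf B(\zeta)$, with the seminorm of Lemma \ref{spec} for the parameters $(\ka(t),0)$. Then $e^\Phi\|\varrho_0Z\|\asymp|\sA|+B$. With large constants $C_2$ and $C_3$, we put
\begin{gather*}
\ta=\bigl(\al_k^2+Mk^{-\f12}\bigr)^{\f12},\qquad P=\ta B+C_2\ta^2N,\qquad P^+=\ta B+C_2\ta^2N^+,\\
\cN=|\sA|+C_3P .
\end{gather*}
Note that $ck^{-1/2}N\le\cN\le CN$ when $|\al_k|\le1$.

\begin{lem}\label{ode}
As long as $|\al_k|\le\al_0$, one has
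\begin{gather}
\bigl|\dot\sA-(\mu_k+\p_t\Phi)\sA-e^\Phi A[F]\bigr|\le Ck^{\f12}P^+,\label{eA}\\
\dot P+ck^{\f12}P^+\le C\ta^2k^{\f12}|\sA|+C\ta\|\tilde F\|,\label{eP}\\
\dot\cN\le\max\bigl\{\Re\mu_k+\p_t\Phi+C\ta^2k^{\f12},\ -ck^{\f12}\bigr\}\,\cN+C\|\tilde F\| .\label{eN}
\end{gather}
\end{lem}

\begin{proof}
Suppose first only that $-\al_1\le\al_k\le1$. Then $\p_t\Phi\le0$. If $L$ and $k_*$ are large, \eqref{V} gives $\cV\le-2k^{1/2}+Ck^{1/2}\mathbf 1_{r\le Ck^{-1/4}}$. We divide \eqref{en} by $N$ and use $k^{1/4}\|\p_r\tilde Z\|\le\|\p_r\tilde Z\|^2/(2N)+\f12k^{1/2}N$. This yields
\begin{equation}\label{slave}
\dot N+k^{\f12}N^+\le Ck^{\f12}\|\zeta\|_{L^2}+\|\tilde F\| .
\end{equation}

Next, \eqref{tay} shows that
\begin{equation}\label{loc}
(\p_t+\cH_k-ikaY)(\varrho_0Z)=\varrho_0F+\mathfrak r,\qquad e^\Phi\|\mathfrak r\|\le CMN^+ .
\end{equation}
Indeed the errors in the coefficients are $O(M(1+z^4))$, the commutator with $\varrho_0$ is supported in $r\ge d$, and $\phi-\Phi=2\theta_0z^2$ on the support of $\varrho_0$.

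We pair \eqref{loc} with $e_k$. By Lemma \ref{mode}, the component $Ae_k$ of $\varrho_0Z$ contributes $\mu_kA$. Since $\dot\ka=O(1)$, the left-hand side of \eqref{eA} is at most $C(|\al_k|k^{1/2}B+MN^+)$, which proves \eqref{eA}. Treating $ikaY\varrho_0Z$ as a source and using Lemma \ref{spec}, we also get
\[
\dot B+ck^{\f12}B\le C\ta k^{\f12}N^++C\|\tilde F\| .
\]
We multiply this inequality by $\ta$ and \eqref{slave} by $C_2\ta^2$, and add. For large $C_2$ the term $N^+$ is absorbed. The terms $CC_2\ta^2k^{1/2}B$ and $2P|\dot{\ta}|/\ta\le2\ta k^{1/2}P$ are absorbed because $\ta$ is small. This proves \eqref{eP}. Finally \eqref{eN} follows from \eqref{eA} and \eqref{eP} if $C_3$ is large.
\end{proof}

For lower bounds we fix $M=M_0=1+2\|\mathfrak b'\|_{L^\infty}$ and use the ratio $\cR=\cR[Z]=P/|\sA|$.

\begin{lem}\label{cone}
There is $R_0>0$ with the following property. Let $k\in S_n\cup S_{n-1}$. Assume that $\cR(s)\le R_0$, and that on $[s,t]\subset I_n$ one has
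\[
|\al_k|\le2\tau_n,\qquad |\dot\al_k|\le M_0-1,\qquad |\p_t\Phi|\le C\tau_nk^{\f12},\qquad \|\tilde F\|\le|\sA| .
\]
Then
\[
\cR(t)\le e^{-ck^{1/2}(t-s)}\cR(s)+C\ta(t)^2,\qquad
\Bigl|\log\f{A(t)}{A(s)}-\int_s^t\mu_k\Bigr|\le C\cR(s)+C\int_s^t\ta^2k^{\f12}.
\]
\end{lem}

\begin{proof}
Let $\cR^+=P^+/|\sA|$, and recall that $\ta^2k^{1/2}\ge1$. If $R_0$ is small, then as long as $\cR\le2R_0$, \eqref{eA} and \eqref{eP} give
\[
\dot\cR+2ck^{\f12}\cR^+\le C\ta^2k^{\f12},\qquad |\dot A/A-\mu_k|\le Ck^{\f12}(\cR^++\ta^2).
\]
Since $\ta=o(1)$ and $|\dot{\ta}|/\ta=o(k^{1/2})$, the first inequality keeps $\cR$ below $2R_0$ and gives the first estimate. It also bounds $\int k^{1/2}\cR^+$, which gives the second.
\end{proof}

\subsection{The upper bound for all frequencies}

\begin{prop}\label{up}
For $0\le k\le K_n$ and $s\le t$ in $I_n$, one has
\begin{equation}\label{upN}
N(t)\preceq e^{\int_s^t\gamma}N(s)+\sup_{t'\in[s,t]}e^{\int_{t'}^t\gamma}\,[F]_0(t'),\qquad \gamma=0.27\,|\dot D_n| .
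\end{equation}
If $k\in S_n$ and $s\ge6\tau_n$, one may take instead $\gamma=-ck^{1/2}\min\{|\al_k|,1\}$.
\end{prop}

\begin{proof}
For $k\le k_*$ this follows from \eqref{en} and \eqref{V}. For $k>k_*$, the interval $I_n$ splits into a bounded number of intervals of the following four types, and it suffices to treat each of them. On each we find an admissible rate, which we compare with $\gamma$ at the end.

\smallskip\noindent$\bullet$ \underline{The case $\al_k\le-\al_1$.} Since $k|a|$ is large, scaling gives
\[
\int_0^{3d}\bigl(\tfrac12|g'|^2+\theta_0k|a|r|g|^2\bigr)dr\ge c(k|a|)^{\f23}\int_0^{3d}|g|^2dr
\]
for every $g\in H^1$. Here $(k|a|)^{2/3}=|\al_k|^{2/3}k^{1/2}$. For large $\al_1$ and $L$, \eqref{V} and Lemma \ref{wt}(3) give the rate $-k^{1/2}$.

\smallskip\noindent$\bullet$ \underline{The case $-\al_1\le\al_k\le-\al_0$.} Let $B'=\mathsf B(\zeta)$, now with the parameters $(\ka(t),\al_k(t))$, so that $B'\asymp\|\zeta\|_{L^2}$. By \eqref{loc} and Lemma \ref{spec},
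\[
\dot B'+ck^{\f12}B'\le CMN^++C\|\tilde F\| .
\]
We add a small multiple of \eqref{slave} and use $M\le Ck^{1/4}$. This gives the rate $-ck^{1/2}$.

\smallskip\noindent$\bullet$ \underline{The case $|\al_k|\le\al_0$.} We use \eqref{eN} with $M=1+\sup_{I_n}|\dot\al_k|$. By \eqref{alpha}, the term $CM$ in $C\ta^2k^{1/2}$ costs a factor $\preceq1$. If $\al_0$ is small, we obtain the rate
\[
\max\bigl\{\Re\mu_k+0.01|\Re\mu_k|+\p_t\Phi,\ -ck^{\f12}\bigr\}.
\]

\smallskip\noindent$\bullet$ \underline{The case $\al_k\ge\al_0$.} The flow is now reversed in a region $r\le Ca$, where our contour has the wrong sign. We bring the contour back to the real axis there. Let $[s,t]$ be the interval considered, and let $\epsilon(t')=\min\{1,k^{1/2}(t'-s),k^{1/2}(t-t')\}$. Let $\xi$ be a smooth cutoff, equal to $1$ on $[0,1]$ and supported in $[0,2]$. Choose $C_1$ so that $\mathfrak p\ge2a$ for $r\ge C_1a$. We apply \eqref{en} with
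\[
\vartheta=\theta_0-\theta_0\epsilon\,\xi\Bigl(\f r{C_1a}\Bigr),\qquad
\phi=\phi_k^{\theta_0}-2\theta_0k^{\f12}\epsilon\,\xi\Bigl(\f r{2C_1a}\Bigr)\psi .
\]
At the times $s$ and $t$ these are the usual contour and weight. Since $\phi\le\phi^\vartheta_k$, we have $\|\tilde F\|\le K_n^C[F]_0$. Also $|\p_r^2Y|^2\le Ca^{-2}\le Ck^{1/2}$.

When $\epsilon=1$, we have $\vartheta=0$ for $r\le C_1a$ and $\p_r\phi=0$ for $r\le2C_1a$. For $r\ge2C_1a$ we have $\vartheta=\theta_0$, and $|\p_r\phi|^2$ is absorbed as before. Hence
\[
\cV\le\varrho\,\p_t\Phi-(1-\varrho)Lk^{\f12}+C_0k^{\f12},
\]
with $C_0$ independent of $L$. When $\epsilon<1$ one has to add $C\al_k^2k^{1/2}$. This lasts for a time at most $2k^{-1/2}$, so by \eqref{alpha} it costs a factor $\preceq1$. For $L\ge C_0$ we obtain the rate $\max\{C_0k^{1/2}+\p_t\Phi,\,0\}$.

\smallskip
It remains to compare these rates with $\gamma$. When $a\le0$, they are at most $-ck^{1/2}\min\{|\al_k|,1\}$. When $a>0$, put $p=k/k_n$. Then $\sigma_n=0$, so that either $\p_t\Phi\le-Lk^{1/2}$ or $\p_t\Phi\le-\f34p|\dot D_n|$. In the first case the rate is nonpositive for large $L$. In the second case, if $\al_k\le\al_0$, we use $\Re\mu_k=p^{3/4}|\dot D_n|$ and
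\[
1.01\,p^{\f34}-\tfrac34p\le\tfrac14(1.01)^4<0.27 .
\]
If $\al_k\ge\al_0$, then $p^{1/4}\ge\al_0/\tau_n$ and $p|\dot D_n|\asymp\al_kp^{1/4}k^{1/2}$. So $\f34p|\dot D_n|\ge C_0k^{1/2}$ for large $n$, and the rate is zero.
\end{proof}

Combining Proposition \ref{up} with Lemma \ref{rot}, we obtain on $I_n$
\begin{equation}\label{upZ}
e^{0.27D_n(t)}[Z]_2(t)\preceq e^{0.27\La_n}[Z]_2(s_n)+\sup_{s_n\le t'\le t}e^{0.27D_n(t')}[F]_0(t').
\end{equation}

\section{The estimates of the approximate solution}\label{app}

\subsection{The definition of $W$}
Let $\beta_n(t)$ be a smooth cutoff at the scale $\tau_n$, equal to $1$ for $t\le7\tau_n$ and to $0$ near $8\tau_n$. For $n=\bar n,\bar n-1,\dots,n_0$, we solve on $I_n$, with the conditions \eqref{bc},
\begin{equation}\label{VW}
\cL_kV_k=Q(W)_k\quad\text{for }|k|\le K_n,\qquad
W_k=\begin{cases}V_k,&|k|\le K_{n-1},\\ \beta_nV_k,&K_{n-1}<|k|\le K_n,\\ 0,&|k|>K_n .\end{cases}
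\end{equation}
At the time $s_{n-1}$, the modes $|k|\le K_{n-1}$ are continued and the others are discarded. This is a quasilinear parabolic system with finitely many unknowns. Its solution exists, and depends continuously on the data, as long as $[V]_2$ remains small. At $t=s_{\bar n}$ we take $V$ real, with frequencies in $\pm S_{\bar n}$, and
\begin{equation}\label{data}
V_k(s_{\bar n})=b_k\,\bigl(0,\ z^4e^{-z^2}\bigr),\qquad z=(ik\ka/2)^{\f14}Y,\quad k\in S_{\bar n}.
\end{equation}
The numbers $b_k>0$ will be chosen in Subsection \ref{shoot}. These data satisfy the compatibility conditions.

We single out the principal waves $X_k$, for $k\in\pm S_n$. They solve $\cL_kX_k=0$ on $I_n$. If $n=\bar n$, they start from the data \eqref{data}. If $n<\bar n$, they are defined on the preceding interval $I_{n+1}$ by
\[
\cL_kX_k=\beta_{n+1}Q(W)_k,\qquad X_k(s_{n+1})=V_k(s_{n+1}).
\]
We write $X^n=\sum_{k\in\pm S_n}X_ke^{ikx}$ and $A_k=A[X_k]$, and we set
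\[
\ell_{n,m}=\log|A_k(t_n)|+\Ga_n\qquad\text{for }k=k_n+\dots+k_m .
\]
We say that $(\mathrm H_n)$ holds if $V$ exists up to the time $s_n$ and if, at this time and for the weights of $I_n$,
\[
[X^n]_2\le e^{-0.22\La_n},\qquad [V-X^n]_2\le e^{-0.3\La_n},\qquad \cR[X_k]\le\tau_n\quad\text{for }k\in S_n .
\]
We say that $(\mathrm T_n)$ holds if $|\ell_{n,m}|\le2\tau_n^{1/2}\Ga_n$ for $n_0\le m\le n$.

\subsection{One stage of the cascade}
The transfer to lower frequencies rests on the following identity, which is proved in Appendix \ref{beat}.

\begin{lem}\label{quad}
Let $k,l>0$ with $k\ne l$, and let $k'=k+l$. On the real axis, let $Z=2\Re(Ae_ke^{ikx}+A'e_{k'}e^{ik'x})$. If $\p_Y^2U$ is replaced by $\ka$ in $Q_2$, then
\[
\w{Q_2(Z)_l,e_l}_l=-\ka\nu_lA'\bar A\,\w{e_l,e_l}_l .
\]
\end{lem}

\begin{prop}\label{stage}
Assume $(\mathrm H_n)$ and $(\mathrm T_n)$. Then $V$ exists on $I_n$, and $[V]_2\le e^{-0.23\Ga_n}$ there. If $n>n_0$, then $(\mathrm H_{n-1})$ holds, and for $n_0\le m<n$,
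\begin{equation}\label{rec}
\ell_{n-1,m}=\ell_{n,m}+\ell_{n,n}+\e_{n,m},\qquad |\e_{n,m}|\le\tau_n^{\f12}\Ga_n .
\end{equation}
\end{prop}

\begin{proof}
We drop the index $n$ from $D_n$, $\La_n$ and $\Ga_n$. Let $\cD(t)$ be the integral of $k_n^{1/2}\min\{|\al_{k_n}|,1\}$ over the interval which separates $t$ from $[5\tau_n,6\tau_n]$. For $t\le t_n$ one has $\cD\asymp D$.

Let $k\in S_n$. The first two derivatives of $\al_k$ are bounded by $k^{o(1)}$. Hence $\cD\ge k^{1/2-o(1)}\min\{|\al_k|,1\}^2$. Each bump of $\al_k$ has one sign, so that also $|\dot\al_k|^2\le k^{o(1)}|\al_k|$. Therefore
\begin{equation}\label{win}
|\al_k|\le k^{-\f1{21}}\quad\text{and}\quad|\dot\al_k|\le1\qquad\text{whenever }\cD\le k^{\f25}.
\end{equation}

\noindent\textbf{Step 1. The principal waves.}
For $k\in S_n$, Lemma \ref{cone} applies to $X_k$ up to the time $6\tau_n$. By \eqref{win} it continues to apply as long as $\cD\le k^{2/5}$. In particular
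\begin{equation}\label{grow}
\log|A_k(t)|=\log|A_k(t_n)|-(1+O(\tau_n))D(t)+O(1)\qquad\text{for }t\le6\tau_n .
\end{equation}
By $(\mathrm T_n)$ and Lemma \ref{wt}(2), it follows that $N\le\exp(-(\f14+o(1))(D+\Ga))$ for $t\le6\tau_n$. Afterwards we use Proposition \ref{up}. Together with Lemma \ref{rot} and $(\mathrm H_n)$, this gives
\begin{equation}\label{X1}
[X^n]_2\le e^{-0.2D-0.24\Ga}\qquad\text{on }I_n .
\end{equation}
Let $[\,\cdot\,]_2^0$ be the norm defined with $\Phi^0$ in place of $\Phi$. We also have
\begin{equation}\label{X2}
e^{-\Phi^0(t,k)}[X_k]_2^0(t)\le k^C|A_k(t_n)|\,e^{-c\cD(t)}\qquad\text{on }I_n .
\end{equation}
Where Lemma \ref{cone} applies, this follows from that lemma, \eqref{reg} and $(\mathrm H_n)$. At later times it follows from \eqref{reg} and the last assertion of Proposition \ref{up}. Indeed $\Phi^0(t,k)$ is then constant, and $\cD\ge k^{2/5}$ absorbs the loss $\exp(Ck^{1/3})$.

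\smallskip\noindent\textbf{Step 2. The other modes.}
Write $V=X^n+V'+V''$, where $V'$ is the part of $V$ with frequencies in $\Sigma=\{k+k':k,k'\in\pm S_n\}$. This set is disjoint from $\pm S_n$. We claim that on $I_n$
\begin{equation}\label{tier}
[V']_2\le e^{-0.27D-0.47\Ga},\qquad [V'']_2\le e^{-0.27D-0.7\Ga}.
\end{equation}
As long as these bounds hold, \eqref{prod} and \eqref{X1} give
\begin{equation}\label{src}
[Q_2(X^n)]_0\preceq e^{-0.4D-0.48\Ga},\qquad [Q(W)-Q_2(X^n)]_0\preceq e^{-0.4D-0.71\Ga}.
\end{equation}
The term $Q_2(X^n)$ forces only $V'$. The initial values contribute $e^{-0.03\La}\le e^{-\Ga}$ to the right-hand side of \eqref{upZ}. Hence \eqref{upZ} improves \eqref{tier} strictly, and a continuity argument proves the claim. This gives the first assertion of the proposition.

Now let $n>n_0$. The elements of $\Sigma$ are of three kinds: those with $|k|\le2k_{n-2}$, those in $\pm S_{n-1}$, and those with $|k|\ge2k_n$.

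For the first kind, Lemma \ref{wt}(2) shows that the estimate of $Q_2(X^n)_k$ improves by the factor $e^{-\Ga}$. For $l\in\pm S_{n-1}$, the difference $V_l-X_l$ vanishes at $s_n$ and is forced by $(1-\beta_n)Q(W)_l$. On the support of $1-\beta_n$ we have $\Phi(t,k)=\rho_nk^{1/2}$ for $k\in S_n$, so the estimate of $Q_2(X^n)_l$ improves by the same factor. In both cases \eqref{upZ} gives the bound $e^{-0.7\Ga}$.

All the modes with $|k|\ge k_n$, including those of $X^n$, gain the factor $e^{-\Ga}$ when the weight is changed at $s_{n-1}$, by Lemma \ref{wt}(4). For the other modes the change costs at most $e^{o(\Ga)}$. Since $\La_{n-1}=2\Ga$, we obtain the first two bounds of $(\mathrm H_{n-1})$.

\smallskip\noindent\textbf{Step 3. The shape of the waves near their peak.}
Let $[t_-,t_+]$ be the interval where $\cD\le\log^2k_n$. Let $k\in S_n$. On this interval, Lemma \ref{cone} gives $\cR\le C\ta^2$. In view of \eqref{win}, this means
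\[
N\le Ce^\Phi|A_k|,\qquad B\le Ck^{-\f1{21}}e^\Phi|A_k| .
\]
We measure $Y$ and $w$ in units of $k^{-1/4}$, $j$ in units of $k^{1/4}$, and $t$ in units of $k^{-1/2}$. Consider the holomorphic function $X_k/A_k-e_k$ in the sector of $\mathcal O$ where $r\le k^{-1/4}\log^2k$. By the last assertion of Lemma \ref{rot} and the local form of \eqref{sch}, it is bounded by $\log^Ck$ in $C^{5/2}$ on each ray. On the edge $\theta=\theta_0$ its $L^2$ norm is $O(k^{-1/21})$, so its supremum there is $O(k^{-c})$. The two-constants theorem, followed by interpolation, gives in these units
\begin{equation}\label{shape}
\|X_k/A_k-e_k\|_{C^2}\le k^{-c}\qquad\text{on the real segment }0\le Y\le k^{-\f14}\log k_n .
\end{equation}

\smallskip\noindent\textbf{Step 4. The beats.}
Fix $l\in S_{n-1}$, and put $k=k_n$ and $k'=k_n+l$. The only way to write $l$ as a sum of two elements of $\pm S_n$ is $l=k'-k$. From now on $\Phi$, $\sA$, $P$, $\cN$ and $\ta$ refer to the wave $X_l$, with $M=M_0$, and $F=\beta_nQ(W)_l$ is its source. The hypotheses of Lemma \ref{cone} on $\al_l$ and $\Phi$ hold on all of $I_n$. Moreover
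\begin{equation}\label{slow}
\Bigl|\int_{t_n}^t\bigl(|\al_l|l^{\f12}+|\p_t\Phi|\bigr)dt'\Bigr|\le C(l/k)^{\f12}\cD(t),
\end{equation}
and for $t\ge t_n$ the left-hand side is also $O(\tau_n\Ga)$. Let
\[
\mathfrak a=e^{\Phi(t_n,l)}|A_k(t_n)A_{k'}(t_n)|=e^{-(\f12+o(1))\Ga}.
\]
Consider the weights of the modes $k'$ and $-k$ defined with $\Phi^0$, and the weight of the mode $l$. Subtract from each its value at the wall. Then the sum of the first two exceeds the third by at least $ck^{1/2}\min\{r^2,1\}$. So \eqref{X2}, \eqref{src} and \eqref{slow} give
\begin{equation}\label{F1}
\|\tilde F\|\le\mathfrak a\bigl(k^Ce^{-c\cD}+e^{-0.4D-0.1\Ga}\bigr)\qquad\text{on }I_n .
\end{equation}

We claim that on $[t_-,t_+]$
\begin{equation}\label{F2}
A[F]=-(1+o(1))\,\ka\nu_lA_{k'}\overline{A_k},\qquad \|\tilde F\|\le k^{o(1)}e^\Phi|A[F]| .
\end{equation}
By \eqref{src}, we may replace $F$ by $Q_2(X^n)_l$. By the comparison of weights just made, the region $r\ge\f12k^{-1/4}\log k$ contributes at most $k^Ce^{-c\log^2k}|A_kA_{k'}|$, on every contour. In the remaining region we use the local bounds of Step 3. Since $l=k^{1-o(1)}$, they show that each term of $Q_2(X^n)_l$ has norm at most $k^{3/4+o(1)}|A_kA_{k'}|$. By Cauchy's theorem we may move the integral which defines $A[F]$ to the real axis. There \eqref{shape} and \eqref{tay} allow us to replace $X_k$, $X_{k'}$ and $\p_Y^2U$ by $A_ke_k$, $A_{k'}e_{k'}$ and $\ka$, with an error $k^{3/4-c}|A_kA_{k'}|$. As $|\nu_l|=k^{3/4-o(1)}$, Lemma \ref{quad} gives \eqref{F2}.

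On $[t_-,t_+]$, the error terms in Lemma \ref{cone} for $A_k$ and $A_{k'}$ are $o(1)$ by \eqref{win}. Also $\int|\mu_{k'}-\mu_k|\le C(l/k)\log^2k=o(1)$. So the argument of $A[F]$ is constant up to $o(1)$, and
\[
\mathcal I:=\int_{t_-}^{t_+}e^\Phi|A[F]|\,dt\asymp\tau_nl^{\f34}\mathfrak a,\qquad
\Bigl|\int_{t_-}^{t_+}e^\Phi A[F]\,dt\Bigr|=(1+o(1))\,\mathcal I .
\]

\smallskip\noindent\textbf{Step 5. The amplitude of the new waves.}
We follow $X_l$ through $I_n$. On $[s_n,t_-]$, the estimates \eqref{eN}, \eqref{slow} and \eqref{F1}, together with $(\mathrm H_n)$, give $\cN(t_-)=o(\mathfrak a)$.

On $[t_-,t_+]$, the integrals of $|\mu_l|$, $|\p_t\Phi|$ and $\ta^2l^{1/2}$ are $o(1)$, and $\ta\le Ck^{-1/21}$. Integrating \eqref{eP} and using \eqref{F2}, we find
\[
P(t_+)+\int_{t_-}^{t_+}l^{\f12}P^+dt\le o(1)\Bigl(\sup_{[t_-,t_+]}|\sA|+\mathcal I\Bigr).
\]
Then \eqref{eA} gives first $\sup|\sA|\le2\mathcal I$, and next $|\sA(t_+)|=(1+o(1))\mathcal I$. In particular $\cR(t_+)=o(1)$.

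For $t\ge t_+$, Lemma \ref{cone} applies as long as $\|\tilde F\|\le|\sA|$. With \eqref{slow}, it gives
\[
|\sA(t)|\ge\mathfrak a\exp\bigl(-\min\{o(1)\cD(t),\ C\tau_n\Ga\}\bigr).
\]
By \eqref{F1} and $\cD\ge\log^2k$, this implies $\|\tilde F\|\le\f12|\sA|$. So the lemma applies up to the time $s_{n-1}$, and we obtain $\cR(s_{n-1})\le Cl^{-1/2}$ and
\[
\log|A_l(s_{n-1})|=\log|A_k(t_n)A_{k'}(t_n)|+O(\tau_n\Ga).
\]
The ratio $\cR$ depends on the weight only through $\phi_l-\Phi$, which decreases when the weight is changed at $s_{n-1}$. This completes the proof of $(\mathrm H_{n-1})$.

Finally, \eqref{grow} uses only the bound on $\cR$, so it holds at the stage $n-1$. It shows that $\log|A_l|$ increases by $2\Ga+O(\tau_n\Ga)$ on $[s_{n-1},t_{n-1}]$. Since $\Ga_{n-1}=O(\tau_n\Ga)$, we obtain \eqref{rec}.
\end{proof}

\subsection{The proof of Proposition \ref{P1}}\label{shoot}
For the data \eqref{data} one has $|A_k|\asymp b_kk^{-1/4}$, because $\int_0^\infty z^4e^{-z^2}\mathfrak h'\,dz\ne0$. If $\theta_0$ is small, their Gaussian decay dominates the weight $\phi^\theta_k-\Phi$. Hence $\cR\le Ck^{-1/4}$ and $[X_k]_2\le k^Ce^\Phi|A_k|$ at $t=s_{\bar n}$. By \eqref{grow} and Lemma \ref{wt}(2), $(\mathrm T_{\bar n})$ then implies $(\mathrm H_{\bar n})$. Each $\ell_{\bar n,m}$ differs from the corresponding $\log b_k$ by a constant, so we may use $\ell=(\ell_{\bar n,m})_{n_0\le m\le\bar n}$ as the free parameter.

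Let $\mathcal K_n$ be the set of those $\ell$ for which $(\mathrm T_{\bar n}),\dots,(\mathrm T_n)$ hold. By Proposition \ref{stage} and downward induction, $\mathcal K_n$ is well defined and compact, and $\e_{n,m}$ is continuous on it. By Tietze's theorem, we extend $\e_{n,m}$ continuously to all $\ell$, keeping the bound $\tau_n^{1/2}\Ga_n$. Brouwer's theorem provides $\ell$ such that
\[
\ell_{\bar n,m}=-\sum_{m<i\le\bar n}\e_{i,m}(\ell)\qquad\text{for }n_0\le m\le\bar n .
\]
We claim that $\ell\in\mathcal K_n$ and $\ell_{n,m}=-\sum_{m<i\le n}\e_{i,m}(\ell)$ for every $n$. Indeed this formula at the stage $n$ implies $(\mathrm T_n)$ and $\ell_{n,n}=0$. Then \eqref{rec} gives the same formula at the stage $n-1$.

For this choice of $\ell$, $W$ exists on $[s_{\bar n},T]$. Assertion (1) follows from $[V]_2\le e^{-0.23\Ga_n}$ and Lemma \ref{wt}(1), on the contour $\theta=0$. The error $E_k$ vanishes for $|k|\le K_{n-1}$. It equals $\dot\beta_nV_k-(1-\beta_n)Q(W)_k$ for $K_{n-1}<|k|\le K_n$, and $-Q(W)_k$ for $|k|>K_n$. For these frequencies the weight is at least $\rho_n|k|^{1/2}$, so \eqref{prod} gives (2).

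For (3), we have $|A_{k_n}(t_n)|=e^{-\Ga_n}$. By \eqref{shape}, the wave $X_{k_n}$ contributes $(\ka+o(1))A_{k_n}$ to $\p_Yw$ at the wall. Since $\Phi(t_n,k_n)\ge\f34\Ga_n$, the contributions of $V''$ and of $j\p_Yw$ are at most $e^{-1.2\Ga_n}$. This ends the proof. \qed

\section{The Gevrey estimate of the correction}\label{cor}

This section contains the proof of Proposition \ref{P2}. The difference $G=Z-W=(g,\tilde g)$ solves
\begin{equation}\label{G}
\cL G=\mathbb P\bigl(Q(W+G)-Q(W)-E\bigr).
\end{equation}
This is a parabolic system with finitely many unknowns, so it suffices to prove a priori estimates. The solution vanishes for $t\le7\tau_{\bar n}$, and we extend it by zero to earlier times. On $I_n$ we set
\[
\Om_k=k_n^{\f54}+|k|,\qquad m_k=\exp\bigl(\rho_*\Om_k^{\f12}\bigr),\qquad \rho_*(t)=\tfrac18\theta_0-L_*t\ge\tfrac1{16}\theta_0,
\]
where $L_*$ is a large constant, fixed before $n_0$. These weights do not increase in time. We define
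\[
\mathcal E=\sum_km_k^2\bigl(\Om_k\|g_k\|_{L^2}^2+\|\tilde g_k\|_{L^2}^2\bigr),\qquad
\mathcal S(t)=\sup_{t'\le t}\sum_km_k(t')^{\f34}\|G_k\|_{\cC^2([t'/2,t'])}.
\]
Let $\mathcal E_1$ be the same sum as $\mathcal E$ with an additional factor $\Om_k^{1/2}$, and let $\mathcal E_2$ be the same sum as $\mathcal E$ with $\p_YG$ in place of $G$. We argue under the bootstrap assumption $\mathcal S(t)\le t$.

\subsection{The estimate of $\mathcal E$}
We use the elementary inequalities
\[
\Om_{|k|+|l|}^{\f12}\le\Om_k^{\f12}+|l|\,\Om_l^{-\f12},\qquad\text{and}\qquad
\Om_{|k|+|l|}^{\f12}\le\Om_k^{\f12}+\tfrac12\Om_l^{\f12}\quad\text{if }|l|\le|k| .
\]
Since $|l|\Om_l^{-1/2}\le\min\{k_n^{-5/8}|l|,|l|^{1/2}\}$, Proposition \ref{P1}(1) and the bootstrap assumption give
\begin{equation}\label{low}
\sum_l\w l^4\Bigl(e^{\rho_*|l|\Om_l^{-1/2}}\|W_l\|_{\cC^2([t/4,t])}+m_l^{\f12}\|G_l\|_{\cC^2([t/4,t])}\Bigr)\le Ct ,
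\end{equation}
where the interval is truncated at $s_{\bar n}$. In each term of $Q(W+G)-Q(W)$, we call \emph{leading} the factor of $G$ with the largest frequency. We estimate it in $L^2$, and the other factors in $W^{2,\infty}(\R_+)$. By the two inequalities above, moving the weight onto the leading factor costs no more than the weights in \eqref{low}. We now differentiate $\mathcal E$ and distinguish three kinds of terms.

\smallskip\noindent$\bullet$ \underline{The leading factor carries $\p_Y^2$.} It is then tested against the same component of $G$. We integrate by parts, and \eqref{bc} removes the boundary term. These terms contribute at most $Ct(\mathcal E_2+\mathcal E)$.

\smallskip\noindent$\bullet$ \underline{The transport terms.} The term $U\p_xG$ contributes nothing. Consider $b\,\p_xG$, where $b$ is the first component of $W$ or of $G$, and where $\p_xG$ is leading. Let $l$ and $k'$ be the frequencies of the two factors, and let $k=k'+l$. Write $\bar m_k$ for $m_k\Om_k^{1/2}$ or $m_k$, according to the component. Since $b$ is real, exchanging $k$ and $k'$ replaces the multiplier $2\bar m_k^2k'$ by $\bar m_k^2k'-\bar m_{k'}^2k$, and
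\[
|\bar m_k^2k'-\bar m_{k'}^2k|\le C\w l^3e^{\rho_*|\Om_k^{1/2}-\Om_{k'}^{1/2}|}\,\bar m_k\bar m_{k'}(\Om_k\Om_{k'})^{\f14}.
\]
If $b$ comes from $W$, we use this for all frequencies. If $b=g$, we use it in the symmetric region $|l|\le\min\{|k|,|k'|\}$. In the remaining region $|k|<|l|\le|k'|$ we have directly $\bar m_k^2|k'|\le2|l|\bar m_k\bar m_{k'}$. By \eqref{low}, these terms contribute at most $C\mathcal E_1$.

\smallskip\noindent$\bullet$ \underline{The other terms.} These include the coupling terms of $\cL$. The leading factor is $g$ or $\tilde g$ in the first equation, and $g$, $\tilde g$ or $\p_xg$ in the second. The worst expression is $m_k^2\Om_k\|g_k\|_{L^2}\|\tilde g_k\|_{L^2}$. Because $g$ is measured with half a derivative more than $\tilde g$, these terms also contribute at most $C\mathcal E_1$.

\smallskip
The error $E$ has frequencies $|k|>K_{n-1}\ge k_n^{5/4}$, for which $m_k\le\exp(\f14\theta_0|k|^{1/2})$. Altogether, on $I_n$,
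\[
\dot{\mathcal E}+2L_*\mathcal E_1+\mathcal E_2\le C\mathcal E_1+\exp(-ck_n^{\f58})\,\mathcal E^{\f12}.
\]
We take $2L_*\ge C$. Since $\mathcal E$ can only jump downward at the times $s_n$, we conclude that
\begin{equation}\label{Eb}
\mathcal E^{\f12}\le\exp(-ck_n^{\f58})\qquad\text{on }I_n .
\end{equation}

\subsection{The estimate of $\mathcal S$}
We multiply \eqref{G} by a cutoff in time which vanishes before $t/4$ and equals $1$ after $t/2$. We apply the Schauder estimate for $\p_t-\p_Y^2$ to each mode, and sum with the submultiplicative weight $m_k(t)^{3/4}$. The terms containing $\p_Y^2G$ have coefficients of size $O(t)$, and the cutoff has H\"older norm $O(t^{-1/4})$. We obtain
\[
\sum_km_k^{\f34}\|G_k\|_{\cC^2([t/2,t])}\le Ct^{\f34}\mathcal S(t)+Ct^{-2}\sum_km_k^{\f34}\w k\|G_k\|_{\cC^0([t/4,t])}.
\]
We use the interpolation inequality $\|G_k\|_{\cC^0}\le\epsilon\|G_k\|_{\cC^2}+C\epsilon^{-C}\|G_k\|_{L^\infty_tL^2}$ with $\epsilon=ct^2\w k^{-1}$. The resulting powers of $\w k$ are absorbed by $m_k^{1/4}$. By \eqref{Eb}, we get $\mathcal S(t)\le\f12\mathcal S(t)+\exp(-ck_n^{5/8})$ on $I_n$. This closes the bootstrap and proves Proposition \ref{P2}. \qed

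\appendix

\section{The proof of Lemma \ref{quad}}\label{beat}

We use the fact that a displacement of the parabola solves the steady equations, although it slips at the wall. Let $H=2\Re(Ah_ke^{ikx}+A'h_{k'}e^{ik'x})$, and put
\[
\eta=Y+\epsilon H,\qquad u=\tfrac\ka2\eta^2,\qquad J=1/\p_Y\eta,\qquad \mathfrak d=u\p_x\eta-J^2\p_Y^2\eta .
\]
A direct computation gives
\begin{equation}\label{disp}
u\p_xu-J^2\p_Y^2u+\ka=\ka\eta\,\mathfrak d,\qquad u\p_xJ-J\p_xu-J^2\p_Y^2J=-J^2\p_Y\mathfrak d .
\end{equation}
Since $\p_Y^2H=\f\ka2Y^2\p_xH$, we have $\mathfrak d=\epsilon^2\mathfrak d_2+O(\epsilon^3)$, where
\[
\mathfrak d_2=\ka YH\p_xH+2\p_YH\p_Y^2H
\]
vanishes at $Y=0$. Moreover
\[
\bigl(u-\tfrac\ka2Y^2,\ J-1\bigr)=\epsilon Z+\epsilon^2Z^*+O(\epsilon^3),\qquad Z^*=\bigl(\tfrac\ka2H^2,\ (\p_YH)^2\bigr).
\]
At order $\epsilon^2$ and frequency $l$, \eqref{disp} reads
\[
\cH_lZ^*_l-Q_2(Z)_l=(\ka Y\mathfrak d_{2,l},\ -\p_Y\mathfrak d_{2,l}).
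\]
By \eqref{pair}, the pairing of the right-hand side with $e_l$ is zero. The second component of $Z_l^*$ satisfies the Neumann condition, while the first equals $\ka A'\bar A$ at $Y=0$. Integrating by parts twice, we get
\[
\w{Q_2(Z)_l,e_l}_l=\w{\cH_lZ^*_l,e_l}_l=-\f{il}{2\ka}\,\ka A'\bar A\;\p_Y(\ka Yh_l)\big|_{Y=0}=-\f{il\ka}2A'\bar A .
\]
Since $\nu_l\w{e_l,e_l}_l=il/2$, the lemma follows. \qed

\section{The proof of Proposition \ref{P3}}\label{eul}

\noindent$\bullet$ \underline{Smoothness and decay.}
By hypothesis, all the $x$ derivatives of $Z$ belong to $\cC^2$. We apply the Schauder estimates of higher order for $\p_t-J^2\p_Y^2$ to the equations of $\p_x^pZ$, by induction on the order and, for each order, on $p$. It follows that $Z$ is smooth and that all its derivatives are bounded.

Let $\mathfrak P=\p_t+u\p_x-J^2\p_Y^2$. For small $c$, the function $\Theta=e^{-cY^2/(1+t)}$ satisfies $\mathfrak P\Theta\ge0$. Since $\mathfrak P(u-f)=0$, the maximum principle for bounded functions gives $|u-f|\le C\Theta$. By interpolation, $\p_xu$ also has Gaussian decay. As $\mathfrak Pj=J\p_xu$, comparison with $C(1+t)\Theta$, for a smaller $c$, shows that $j$ has Gaussian decay. By interpolation again, so do all the derivatives of $Z$. Hence $y-Y$ is bounded together with all its derivatives. In the Eulerian variables, $u$ is therefore smooth with bounded derivatives, and $u-U$ has Gaussian decay.

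\smallskip\noindent$\bullet$ \underline{Conormal Gevrey estimates.}
The Eulerian $x$ derivative involves $\p_Y$, with a coefficient which vanishes at the wall. So we need estimates for the vector field $\mathcal T=\tanh Y\,\p_Y$, whose flow is $Y_\sigma=\operatorname{arsinh}(e^\sigma\sinh Y)$. The function $Z(t,x,Y_\sigma)$ satisfies \eqref{bc}. It solves \eqref{Z} with $\p_Y$ replaced by $(\p_YY_\sigma)^{-1}\p_Y$, and with $U$ and $\p_Y^2U$ evaluated at $Y_\sigma$. Since $U$ is holomorphic in a sector, these coefficients are analytic in $\sigma$ with values in $\cC^0$.

Fix $s>2$ and a small $\epsilon>0$, and put
\[
a_q=(q!)^{-s}\max_{m+p=q}\epsilon^m\sup_x\|\mathcal T^m\p_x^pZ\|_{\cC^2}.
\]
For $m+p=q$ we have
\begin{equation}\label{dx}
(q!)^{-s}\epsilon^m\|\mathcal T^m\p_x^{p+1}Z\|_{\cC^0}\le C\epsilon a_q+C^{q+1}.
\end{equation}
For $m=0$ this is the hypothesis on $Z$. For $m\ge1$ it holds because $\mathcal T$ maps $\cC^2$ into $\cC^0$.

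Apply $\p_\sigma^m\p_x^p$ to the equation at $\sigma=0$, and consider the terms in which all $q$ derivatives fall on a single factor $Z$. Those which contain an additional $\p_x$ are estimated by \eqref{dx}, and the term $C\epsilon a_q$ is absorbed. The others form a linear parabolic system for $\mathcal T^m\p_x^pZ$, whose coefficients do not depend on $q$. With $\bar a_q=a_q+C^{q+1}$, the Schauder estimate and the Leibniz rule give
\[
\bar a_q\le C^{q+1}+\sum_{\substack{q_0+q_1+q_2+q_3=q\\ q_1,q_2,q_3<q}}C^{q_0+1}\,\bar a_{q_1}\bar a_{q_2}\bar a_{q_3}.
\]
In each term of the sum, either $q_0\ge1$ or at least two of the other indices are positive. Hence, for a large constant $R$, the bound $\bar a_q\le R^{q-1/2}(q+1)^{-2}$ follows by induction on $q\ge1$. Thus $Z(t,x,Y_\sigma)$ is of Gevrey class $s$ in $(x,\sigma)$, uniformly in $(t,Y)$. By interpolation with the Gaussian decay of $Z$, its Gevrey bounds for $|\sigma|\le1$ hold with an additional factor $e^{-cY^2}$.

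\smallskip\noindent$\bullet$ \underline{The change of variables.}
For fixed $t$ and $Y>0$, consider the function
\[
(x,\sigma)\mapsto\f{y(t,x,Y_\sigma)-Y}{\tanh Y}=\f1{\tanh Y}\Bigl(Y_\sigma-Y+\int_0^{Y_\sigma}(J^{-1}-1)\,dY'\Bigr).
\]
Changing variables in the integral by the flow, we see that it is of Gevrey class $s$ for $|\sigma|\le1$, uniformly in $(t,Y)$. Its $\sigma$ derivative is $\tanh Y_\sigma/(J\tanh Y)\asymp1$. Gevrey classes are stable under composition and under the implicit function theorem, with uniform bounds \cite{Ko}. Therefore, in the Eulerian variables,
\[
|\p_x^p(u-U)|\le C^{p+1}(p!)^se^{-cy^2}.
\]
The Fourier coefficients of $u-U$ are thus $O(e^{-c'|k|^{1/s}-cy^2})$ for some $c'>0$, and all their derivatives in $(t,y)$ are bounded. One more interpolation gives \eqref{gev}. \qed

\end{document}
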